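\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\tB}{\widetilde{\mathbb{B}}}
\newcommand{\bC}{\mathbf{C}}
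\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[The Langlands parameter: the orbit method]{On the Langlands Parameter of an Irreducible Representation: Wild Ramification and the Orbit Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11S37, 22E50; Secondary 11S15, 14G45}
\keywords{Local Langlands correspondence, wild ramification, orbit method}

\begin{abstract}
Let $\pi$ be an irreducible representation of a connected reductive group $G$ over a $p$-adic field. We compute the Fargues--Scholze parameter of $\pi$ on a ramification subgroup which does not depend on $\pi$. The answer is an explicit homomorphism into the dual torus, read off from a coadjoint orbit occurring in the restriction of $\pi$ to a fixed compact open subgroup. There is no hypothesis on $G$, $p$ or $\pi$. We deduce a ramification theorem for all reductive groups and a formula for the conductors of all functorial lifts of $\pi$, both with bounded error.
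\end{abstract}

\maketitle

\section{Introduction}\label{introduction}
Let $F$ be a finite extension of $\Q_p$ with Weil group $W$, and let $G$ be a connected reductive group over $F$. Fargues and Scholze \cite{FS} attached a semisimple Langlands parameter $\varphi_{\pi}$ to every irreducible smooth complex representation $\pi$ of $G(F)$. In this work we give a formula for $\varphi_{\pi}$ on the upper numbering ramification subgroup $W^c$, where $c$ is one constant which serves for all $\pi$. The formula therefore describes all of the wild ramification of $\varphi_{\pi}$, however deep, apart from a layer of bounded depth. The group $G$ may be wildly ramified and $p$ may be any prime.

The restriction to wild inertia is the least accessible part of a parameter. For simple supercuspidal representations of $\SO_{2l}$, it is the part which Adrian and Kaplan \cite{AK} could not obtain from their computation of twisted $\gamma$-factors (see \cite{AHKO} for the subsequent treatment of dyadic fields). For a general group and small $p$ neither Rankin--Selberg integrals nor tame inducing data suffice. We use instead a description of $\pi$ which is available for every $p$, namely its decomposition under a small compact open subgroup.

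To state the result, fix a nontrivial character $\psi$ of $F$ and a small lattice $\Lambda$ in $\g=\mathrm{Lie}\,G(F)$. By Howe \cite{Howe}, each $X\in\g^*$ defines an irreducible representation $\rho_X$ of the group $\exp\Lambda$. Put
\begin{align*}
\Omega_{\Lambda}(\pi)=\{X\in\g^*:\rho_X\text{ occurs in }\pi\}.
\end{align*}
Fix a finite Galois extension $E/F$ which splits every maximal torus of $G$. For $b\in E$, define a character of the inertia group of $E$ by
\begin{align*}
\xi_b(w)=\psi\big(\tr_{E/F}(b\log\Art_E(w))\big),
\end{align*}
where $\Art_E$ is the reciprocity map. Let $T$ be a maximal torus and regard $\ft^*$ as the space of $T$-fixed vectors in $\g^*$. For $X\in\ft^*$ and $\lambda\in X_*(T)=X^*(\widehat{T})$, set $\lambda(X)=X(d\lambda(1))\in E$. For large $c$ we then have a homomorphism
\begin{align*}
\xi_X:W^c\rightarrow\widehat{T}\subset\widehat{G},\qquad \lambda\circ\xi_X=\xi_{\lambda(X)}.
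\end{align*}
Our main theorem says that this homomorphism is the Langlands parameter.

\begin{thm}\label{main}
Let $T_1,\ldots,T_n$ represent the $G(F)$-conjugacy classes of maximal tori, and let $\Lambda$ be a sufficiently small multiple of a given lattice. There is a constant $c$ such that the following holds for every irreducible representation $\pi$ of $G(F)$.
\begin{enumerate}[leftmargin=*]
\item\label{main 1} The set $\Omega_{\Lambda}(\pi)$ meets $\ft_i^*$ for some $i$.
\item\label{main 2} For every $i$ and every $X\in\Omega_{\Lambda}(\pi)\cap\ft_i^*$, the restriction of $\varphi_{\pi}$ to $W^c$ is $\widehat{G}$-conjugate to $\xi_X$.
\end{enumerate}
\end{thm}

For example take $G=\SO_{2l}$, over any $F$, and identify $\g^*$ with $\g$ by $\tfrac12\tr(XY)$. If $X$ has eigenvalues $\pm b_1,\ldots,\pm b_l$, the $2l$-dimensional representation $\varphi_{\pi}$ restricts on $W^c$ to $\bigoplus_i(\xi_{b_i}\oplus\xi_{b_i}^{-1})$. By \cite[Theorem~II]{DHKZ} this is also a statement about Arthur's parameter.

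Write $X_{\pi}$ for any element as in part~\eqref{main 2}. For $X,X'\in\g^*$, conjugate their semisimple parts into $X^*(T)\otimes\overline{F}$, and let $d(X,X')$ be the distance between the two Weyl orbits for a fixed invariant norm. Let $q$ be the cardinality of the residue field and $\log^+x=\max(0,\log_qx)$.

\begin{cor}\label{consequences}
The following statements hold, with constants independent of all representations involved.
\begin{enumerate}[leftmargin=*]
\item\label{cor 1} The infimum of those $v>0$ for which $\varphi_{\pi}$ and $\varphi_{\pi'}$ are conjugate on $W^v$ equals $\log^+d(X_{\pi},X_{\pi'})+O(1)$.
\item\label{cor 2} Let $r$ be a representation of $\widehat{G}\rtimes\mathrm{Gal}(E/F)$, and let $\tau$ be a character of $F^*$ with $\tau(\exp y)=\psi(by)$ for $|y|\leq|p|^2$. Then, summing over the weights of $r$ with multiplicity,
\begin{align*}
\mathrm{Swan}((r\circ\varphi_{\pi})\otimes\tau)=\sum_{\lambda}\log^+|\lambda(X_{\pi})+b|+O(\dim r).
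\end{align*}
\item\label{cor 3} On the whole Weil group, $\varphi_{\pi}=\varphi_{\chi}\cdot\varphi_0$, where $\varphi_0$ is a parameter of bounded depth. Here $\chi$ is a character of $M_{\ab}(F)$ for a twisted Levi subgroup $M$, given near the identity by the central component of $X_{\pi}\in\m^*$, and $\varphi_{\chi}$ is the corresponding cocycle with values in the center of $\widehat{M}$.
\end{enumerate}
\end{cor}

The constant $c$ comes from a compactness argument and we do not estimate it. In particular, the theorem gives no information on a representation of small depth, such as a simple supercuspidal one. The assumption that $F$ has characteristic $0$ is used throughout.

The closest earlier result is due to Cotner and Feng \cite{CF}. They computed $\varphi_{\pi}$ on the whole inertia group for the supercuspidal representations of Yu. These exhaust the supercuspidal representations when $G$ is tame and $p$ does not divide the order of the Weyl group, and in that range their result is more precise than ours. Their method is modular functoriality, and they single out base change of degree $p$ as the main difficulty in reaching wilder representations. Our argument uses no base change. For tame groups, Chen, DeBacker and Tsai \cite{CDT} constructed from a Moy--Prasad type a candidate for the parameter on the ramification group indexed by the depth of $\pi$. For $\GL_n$, an exact form of Corollary~\ref{consequences}~\eqref{cor 1}, in terms of endo-classes, is the higher ramification theorem of Bushnell and Henniart \cite{BH}. The idea of attaching a semisimple element of $\g^*$ to $\pi$ goes back to Howe \cite{Howe}, and was developed for large $p$ by Kim and Murnaghan \cite{KM}.

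Our tool is a Hecke operator with two legs, one of which moves in a small disc around the other. The monodromy of the disc contains $W^c$. The element $X$ determines a twisted Levi subgroup $M$, and we study the Hecke operator on a tube around a small piece of the affine Grassmannian of $M$. On this tube the sheaf defined by $\pi$ has a direct summand which is a product of a Lubin--Tate character and a Heisenberg local system. A geometric form of the identity for the absolute value of a Gauss sum shows that the tube contributes to the cohomology. The principle that a tube contributes once its compactly supported cohomology survives in ordinary cohomology is familiar from the work of Boyarchenko--Weinstein \cite{BW}, Mieda \cite{Mieda} and Imai--Tsushima \cite{IT} on the Lubin--Tate tower. Here $M$ need not be a torus, and we do not have to compute the cohomology of the tube.

The paper is arranged as follows. Hecke operators are recalled in \S~\ref{notation}, and $\Omega_{\Lambda}(\pi)$ is studied in \S~\ref{support}. The main computation occupies \S~\ref{computation}. Theorem~\ref{main} and its corollary are proved in \S~\ref{parameter}. The facts we need about discs on the Fargues--Fontaine curve are established in \S~\ref{disc}.

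\section{The groups and the Hecke operators}\label{notation}
Let $\fo$ be the ring of integers of $F$ and $\varpi$ a uniformizer, $|\varpi|=q^{-1}$. We may assume that $\psi$ is trivial on $\fo$. Fix a faithful representation of $G$ and norms on $\g$ and $\g^*$. The letter $C$ denotes a constant, and ``bounded'' means bounded independently of $\pi$ and $X$.

For large $c$, the group $W^c$ lies in the inertia group of $E$, and $\Art_E(W^c)$ is the group of units of level $e(E/F)c+O(1)$ \cite[Chapters~IV, XV]{Serre}. Hence
\begin{align}\label{break}
|b|\leq q^{c-C}\ \Longrightarrow\ \xi_b|_{W^c}=1\ \Longrightarrow\ |b|\leq q^{c+C}.
\end{align}
If $\chi$ is a character of a torus split by $E$, then $\lambda\circ\varphi_{\chi}=\chi\circ N_{E/F}\circ\lambda\circ\Art_E$ on $W_E$. Thus if $\chi(\exp Y)=\psi(X(Y))$ on a fixed lattice, we have $\varphi_{\chi}=\xi_X$ on a fixed $W^c$.

We use the notation of \cite{FS} for the Fargues--Fontaine curve, and the sheaf theory of \cite{ECD}. Let $\bC$ be the tilt of the completion of $\overline{F}$. All our v-sheaves are over $\Spa\,\bC$. For an affinoid perfectoid $S$ over $\bC$, let $\cX_S=Y_S/\mathrm{Frob}$ be the relative curve. Fix $m_0\geq2$ and put
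\begin{align*}
t=(\varpi-[\varpi^{\flat}])/\varpi^{m_0},\qquad D_S=\{|t|\leq1\},\qquad \partial_S=\{|t|=1\}.
\end{align*}
These subsets of $Y_S$ embed in $\cX_S$. Let $D'_S$ be the complement of $\{|t|<1\}$ in $\cX_S$. Then $D_S$ and $D'_S$ are quasicompact open sets which cover $\cX_S$ and intersect in $\partial_S$. We usually omit $S$, so that $\cO(D)$, $\cO(D')$ and $\cO(\partial)$ are v-sheaves. They carry supremum norms, with unit balls $\cO^{\circ}$. Let $x_0$ be the point $t=0$. We take $m_0$ so large that $E$ embeds in $\cO(D_{\bC})$, compatibly with its embedding in the residue field of $x_0$.

For $m>m_0$, let $\fD_m$ be the diamond of the disc $\{|\varpi-[\varpi^{\flat}]|\leq|\varpi|^m\}$ in $Y_{\bC}$. It maps to $\mathrm{Spd}\,\breve{E}$, so a smooth representation of $W_E$ defines a sheaf on it. A point $x\in\fD_m(S)$ defines a degree one divisor of $\cX_S$, disjoint from $D'_S$. The next proposition is proved in \S~\ref{disc}.

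\begin{prop}\label{disc facts}
\begin{enumerate}[leftmargin=*]
\item\label{maximum} The norm of $f\in\cO(D)$ equals the norm of its restriction to $\partial$.
\item\label{monodromy} Given two smooth representations of $W_E$ and a morphism between the corresponding sheaves on $\fD_m$, its stalk at $x_0$ commutes with $W^{m-1}\cap W_E$.
\item\label{cousin} There is an integer $a\geq1$ such that every section of $\varpi^a\cO^{\circ}(\partial)$ lies v-locally in $\cO^{\circ}(D')+\cO^{\circ}(D)$.
\end{enumerate}
\end{prop}

Fix $a'$ with $|\varpi^{a'}|\leq|p^3\varpi^{2a}|$. Call an $\fo$-lattice $\fL$ in the Lie algebra of an $F$-group \emph{thin} if $[\fL,\fL]\subset\varpi^{a'}\fL$ and $\exp$ identifies $\fL$, with its Campbell--Hausdorff product $*$, with a compact subgroup. Small multiples of any lattice are thin, and so are conjugates, finite intersections and homomorphic images of thin lattices. If $\fL\subset\g$ is thin and consists of matrices divisible by $p^2$, write $\fL[\partial]$ for the group $\exp(\fL\otimes\cO^{\circ}(\partial))$, and define $\fL[D]$ and $\fL[D']$ similarly.

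\begin{lem}\label{factorization}
Every $g\in(\varpi^a\fL)[\partial]$ is v-locally a product $h'h$ with $h'\in\fL[D']$ and $h\in\fL[D]$. The possible factors $h'$ form a torsor under $\exp\fL$.
\end{lem}
\begin{proof}
Suppose $\log g\in\varpi^j\fL\otimes\cO^{\circ}(\partial)$ with $j\geq a$. By Proposition~\ref{disc facts}~\eqref{cousin} we can write $\log g=Y'+Y$, with $Y'$ and $Y$ in $\varpi^{j-a}\fL\otimes\cO^{\circ}$ on $D'$ and $D$ respectively. Then $\exp(-Y')g\exp(-Y)\in(\varpi^{j+1}\fL)[\partial]$. Iterate, and pass to the limit of the covers. The second assertion holds because $H^0(\cX_S,\cO)=\underline{F}(S)$.
\end{proof}

We now describe the Hecke operators. Let $\ell\ne p$ and $k=\overline{\mathbb{F}}_{\ell}$. We ignore Tate twists, and view $p$-power roots of unity as elements of $k$. Let $f:\Gr\rightarrow\fD_m$ be the Beilinson--Drinfeld Grassmannian of $G$ with one leg at the variable point $x$ and one at $x_0$. A point $y$ of $\Gr$ defines a modification $\cE(y)$ of the trivial $G$-bundle. If $y$ is represented by a meromorphic $G$-valued function $g$ on $D$, a trivialization of $\cE(y)$ is an element $h'\in G(\cO(D'))$ with $h'^{-1}g\in G(\cO(D))$. So in the situation of Lemma~\ref{factorization}, the $G(F)$-torsor of trivializations has a canonical reduction to $\exp\fL$.

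A smooth $k$-representation $\pi$ of $G(F)$ is a sheaf on the locus of trivial bundles, which is open in $\mathrm{Bun}_G$ \cite[Theorem~III.2.4]{FS}. Extend it by zero. Given a cocharacter $\mu$ of $G_E$, write $t^{\mu}=\mu(t)$, and let $\cA$ be the pullback of this sheaf along $y\mapsto\cE(t^{-\mu}y)$. For a representation $V$ of $\widehat{G}$ with Satake sheaf $\cS_V$, put
\begin{align*}
\cM^i(V)=H^i(\Gr_{x_0},\cA\otimes\cS_V).
\end{align*}
This is the cohomology of the stalk of the Hecke transform $T_V(\pi)$ at $\cE(t^{-\mu})$. We normalize so that the representation $V_{\lambda}$ of highest weight $\lambda$ corresponds to the orbit of $t^{\lambda}$, and we normalize $\Art_E$ to agree with the resulting correspondence for tori. (The opposite convention applies the Chevalley involution to both $\varphi_{\pi}$ and $\xi_X$.) We need the following results.
\begin{enumerate}[label=(H\arabic*),leftmargin=*]
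\item\label{H1} The group $W_E\times W_E$ acts on $\cM^i(V\otimes V')$, and $R^if_*(\cA\otimes\cS_{V\boxtimes V'})$ is the sheaf on $\fD_m$ attached to the action of the first factor \cite[\S~IX.2]{FS}.
\item\label{H2} Assume that $\ell$ does not divide $|\pi_1(\widehat{G})_{\mathrm{tors}}|$ and fix $w\in W_E$. Every equivariant polynomial map $\widehat{G}\rightarrow\mathrm{Hom}(V,V')$ induces a map $\cM^i(V)\rightarrow\cM^i(V')$, compatibly with sums and composition. Constant maps act by functoriality, and $g\mapsto g\otimes1$ acts by $(w,1)$. If $\pi$ is irreducible, an invariant function $\phi$ acts by the scalar $\phi(\varphi_{\pi}(w))$. This is the spectral action \cite[Theorem~X.0.1]{FS}, composed with evaluation of parameters at $w$.
\item\label{H3} The map $\pi\mapsto\varphi_{\pi}$ is the usual correspondence for tori, and is compatible with twisting and with subquotients of parabolic induction \cite[Theorem~I.9.6]{FS}. For complex representations it does not depend on $\ell$ or on the isomorphism $\overline{\Q}_{\ell}\cong\mathbb{C}$ \cite[Theorem~1.1]{Scholze}.
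\end{enumerate}

\section{The coadjoint orbits of an irreducible representation}\label{support}
Let $\Lambda\subset\g$ be thin, $K=\exp\Lambda$ and $\Lambda^{\perp}=\{X\in\g^*:\psi(X(\Lambda))=1\}$. According to \cite[Theorem~1.1]{Howe} (see also \cite{BS}), the irreducible representations of $K$ correspond to the $K$-orbits $O$ in $\g^*/\Lambda^{\perp}$, and
\begin{align}\label{kirillov}
\tr\,\rho_X(\exp Y)=|O|^{-1/2}\sum_{X'\in O}\psi(X'(Y)),\qquad O=K\cdot X.
\end{align}
Clearly $\Omega_{g\Lambda}(\pi)=g\Omega_{\Lambda}(\pi)$ for $g\in G(F)$. Since the coefficients in \eqref{kirillov} are positive, restricting characters and taking inner products gives two further properties.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K1} If $\Lambda'\subset\Lambda$ is thin, then $\Omega_{\Lambda'}(\pi)=\Omega_{\Lambda}(\pi)+\Lambda'^{\perp}$.
\item\label{K2} If $g$ intertwines $\rho_X$ with $\rho_{X'}$, some element of $KgK$ carries a point of $X+\Lambda^{\perp}$ into $X'+\Lambda^{\perp}$. Such a $g$ exists when $X,X'\in\Omega_{\Lambda}(\pi)$ and $\pi$ is irreducible.
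\end{enumerate}

\begin{prop}\label{existence}
Part~\eqref{main 1} of Theorem~\ref{main} holds.
\end{prop}
\begin{proof}
Put $\delta(X)=\dist(X,\bigcup_i\ft_i^*)$. We claim that for a maximal torus $T$ and $\epsilon>0$ there is a compact set $\mathcal{C}\subset G(F)$ such that for each $X$, some $g\in\mathcal{C}$ satisfies $\delta(gX)\leq\epsilon\,\dist(X,\ft^*)$.

We argue by induction on $\dim G$. Central vectors lie in every $\ft_i^*$, so we can assume $G$ is semisimple. By homogeneity and compactness, it suffices to treat $X$ near a given $X_0\ne0$. Suppose $X_0\notin\ft^*$. The closure of its orbit contains its semisimple part and hence meets $\bigcup_i\ft_i^*$, so a single $g$ works near $X_0$. Suppose $X_0\in\ft^*$, and let $H\ne G$ be its centralizer. The map $(Z,X')\mapsto\exp(Z)X'$ from $\mathfrak{h}^{\perp}\times\mathfrak{h}^*$ to $\g^*$ is an analytic isomorphism near $(0,X_0)$. Thus $X=\exp(Z)X'$ with $\dist(X',\ft^*)\leq C\dist(X,\ft^*)$. Apply the claim for $H$ to $X'$, with a smaller $\epsilon$, and conjugate the finitely many resulting tori of $H$ to the $T_i$. This proves the claim.

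Choose one $\mathcal{C}\ni1$ for $\epsilon=1/2$ and all the $T_i$, and set $\Lambda'=\bigcap_{g\in\mathcal{C}}g\Lambda$. By \ref{K1}, $g\Omega_{\Lambda}(\pi)\subset\Omega_{\Lambda}(\pi)+\Lambda'^{\perp}$ for $g\in\mathcal{C}$. Let $B$ be the radius of $\Lambda'^{\perp}$. For each $X\in\Omega_{\Lambda}(\pi)$ we get $X'\in\Omega_{\Lambda}(\pi)$ with $\delta(X')\leq\max(B,\delta(X)/2)$. Hence $\delta\leq B$ somewhere on $\Omega_{\Lambda}(\pi)$. Since $B$ is independent of $\pi$, it remains to shrink $\Lambda$ and use \ref{K1}.
\end{proof}

Fix a maximal torus $T$. By a twisted Levi subgroup we mean an $F$-subgroup $M\supset T$ such that $M_E$ is a Levi subgroup of $G_E$. Write $\g=\m\oplus\w$ for the $M$-stable decomposition and $\mathsf{W}_M$ for the absolute Weyl group. For $X\in\ft^*$, let $\Delta_M(X)$ be the minimum of $|\alpha^{\vee}(X)|$ over the roots outside $M$, with $\Delta_G=\infty$.

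\begin{lem}\label{gap}
Let $X\in\ft^*$.
\begin{enumerate}[leftmargin=*]
\item\label{gap 1} Given a function $B\mapsto\Delta(B)$, there is a finite set of positive numbers, independent of $X$, with the following property. For some $B$ in this set and some $M$, the projection $\beta$ of $X$ to the $M$-fixed vectors satisfies $|X-\beta|\leq B$ and $\Delta_M(\beta)=\Delta_M(X)\geq\Delta(B)$.
\item\label{gap 2} Assume $\Delta_M(X)$ is large in terms of $B$ and $\Lambda$. Then each $X+Y$ with $|Y|\leq B$ is $K$-conjugate to some $X+Y'$ with $Y'\in\m^*$ and $|Y'|\leq CB$. Moreover, each $\omega\in\mathsf{W}_G$ with $|\omega X-X|\leq B$ belongs to $\mathsf{W}_M$.
\item\label{gap 3} If $Y\in\g^*$ is bounded, so is $d(X,X+Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a rapidly increasing sequence $B_0<B_1<\cdots$. For some $j$ not exceeding the number of roots, no $|\alpha^{\vee}(X)|$ lies in $(B_j,B_{j+1}]$. The roots with $|\alpha^{\vee}(X)|\leq B_j$ then form a Galois stable Levi subsystem, and $|X-\beta|\leq CB_j$. This gives \eqref{gap 1}.

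The map $Z\mapsto\mathrm{ad}^*(Z)X$ is a bijection $\w\rightarrow\w^*$, whose inverse has norm at most $C/\Delta_M(X)$. Conjugating by $\exp Z$, with $\mathrm{ad}^*(Z)X=-Y_{\w}$, removes the component $Y_{\w}$ at the cost of an error of size at most $CB|Y_{\w}|/\Delta_M(X)$. Iteration proves the first half of \eqref{gap 2}. For the second half, the average of $X$ over the powers of $\omega$ is within $CB$ of $X$. Its stabilizer is generated by reflections, and these belong to $\mathsf{W}_M$.

By \eqref{gap 1} and \eqref{gap 2}, $X+Y$ is conjugate to $\beta+Y''$ with $X-\beta$ and $Y''\in\m^*$ bounded. The semisimple part of $Y''$ is $M(\overline{F})$-conjugate to a bounded element of $\ft^*\otimes\overline{F}$, and \eqref{gap 3} follows.
\end{proof}

\begin{lem}\label{elliptic}
Let $\pi$ be supercuspidal and $X\in\Omega_{\Lambda}(\pi)\cap\ft^*$. If $\Delta_M(X)$ exceeds a fixed constant, the connected center of $M\cap G_{\mathrm{der}}$ is anisotropic.
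\end{lem}
\begin{proof}
Otherwise $M\subset L$ for a proper parabolic $F$-subgroup $Q=LN$, and $\Delta_L(X)$ is large. By \ref{K1} we can assume that $K$ has an Iwahori decomposition with respect to $Q$. Let $\Phi(g)$ be the trace of $\pi(g)$ composed with the projector onto the $\rho_X$-isotypic space. Since $\pi$ is supercuspidal, $\int_{N(F)}\Phi(n)\,dn=0$.

If $\Phi(n)\ne0$, then $n$ intertwines $\rho_X$. By \ref{K2} and Lemma~\ref{gap}~\eqref{gap 2}, some $g\in KnK$ carries $X+Y$ to $X+Y'$, with $Y,Y'\in\mathfrak{l}^*$ bounded. By Lemma~\ref{gap}~\eqref{gap 3} for $L$, the two semisimple parts are $L(\overline{F})$-conjugate to elements of $\ft^*\otimes\overline{F}$ at bounded distance from $X$. Their centralizers lie in $L$, and any Weyl element relating them lies in $\mathsf{W}_L$. Hence $g\in L(F)$ and $n\in(K\cap N)\overline{Q}(K\cap N)$, where $\overline{Q}$ is the opposite parabolic subgroup. This forces $n\in K$. The integral is therefore a positive multiple of $\int_{K\cap N}\tr\,\rho_X$. This is positive by \eqref{kirillov}, because $X$ vanishes on $\mathfrak{n}$, and we have a contradiction.
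\end{proof}

\begin{lem}\label{induced}
Fix a parabolic subgroup $Q=LN$, a maximal torus $T'\subset L$ and a thin lattice $\Lambda'\subset\mathfrak{l}$. Let $\pi$ be a subquotient of the representation induced from an irreducible representation $\sigma$ of $L(F)$. If $X\in\Omega_{\Lambda}(\pi)\cap\ft^*$ and $X'\in\Omega_{\Lambda'}(\sigma)\cap\ft'^*$, then $d(X,X')$ is bounded.
\end{lem}
\begin{proof}
Conjugate $(X,T,\Lambda)$ by one of finitely many representatives of $Q(F)\backslash G(F)/K$. By Mackey's formula we can then assume that $\rho_X|_{K\cap Q}$ contains a constituent $\rho_{X_1}$ of $\sigma$. Here $X_1\in\mathfrak{l}^*$, and $\rho_{X_1}$ is taken with respect to the image of $\Lambda\cap\mathfrak{q}$ in $\mathfrak{l}$. By \eqref{kirillov}, some $X_2\in K\cdot X+\Lambda^{\perp}$ vanishes on $\mathfrak{n}$ and restricts to $X_1$ on $\mathfrak{l}$. By \ref{K1} and \ref{K2} for $\sigma$, there are bounded $Y,Y'\in\mathfrak{l}^*$ such that $X_1+Y$ is conjugate to $X'+Y'$. The semisimple parts of $X_2+Y$ and $X_1+Y$ are conjugate. Now apply Lemma~\ref{gap}~\eqref{gap 3} to $X$ and to $X'$.
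\end{proof}

\section{The computation of the Hecke eigenvalue}\label{computation}
Throughout this section we fix $\ell$, a maximal torus $T$, and a twisted Levi subgroup $M$ such that the connected center $Z$ of $M\cap G_{\mathrm{der}}$ is anisotropic. Choose a parabolic subgroup $P=M_EU$ of $G_E$, and a Borel subgroup between $T_E$ and $P$. Fix $\mu\in X_*(Z)$ such that $\langle\alpha,\mu\rangle>0$ for the roots of $U$, and such that the $Z$-bundle $\cE(t^{-\mu})$ on $\cX_{\bC}$ has a trivialization $\zeta$. The second condition is achieved by passing to a multiple, since $Z$-bundles are classified by the finite group of Galois coinvariants of $X_*(Z)$.

Let $\omega_M$ be the longest element of $\mathsf{W}_M$, and put $\lambda'=\mu-\omega_M\lambda$ for $\lambda\in X_*(T)$. Fix a finite set $\Sigma$ of dominant $\lambda$ for which $\lambda'$ is dominant. Constants may depend on all these data. They do not depend on the $M$-fixed vector $\beta\in\g^*$, which we now introduce, assuming $\Delta_M(\beta)\geq\Delta>0$.

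Put $\langle y,y'\rangle=\beta([y,y'])$. For a Chevalley basis over $E$ we have $\langle e_{\alpha},e_{-\alpha}\rangle=\alpha^{\vee}(\beta)$, and the other pairings of root vectors vanish. Thus the form is symplectic on $\w$. Define a norm on $\w\otimes\cO(\partial)$ by
\begin{align*}
\Big\|\sum_{\alpha}y_{\alpha}e_{\alpha}\Big\|=\max_{\alpha}|\alpha^{\vee}(\beta)|^{1/2}\|y_{\alpha}\|.
\end{align*}
The Galois group distorts this norm on $\w\otimes E$ by a bounded factor. Expanding in a basis of $E/F$ by means of the trace, we see that it is equivalent, uniformly in $\beta$, to the maximum norm $|\cdot|$ for some $F$-basis of $\w$. We use this norm on $\w$ and a fixed maximum norm on $\m$. The ultrametric inequality for the numbers $\alpha^{\vee}(\beta)$ shows that for $y,y'\in\w$ and $z\in\m$,
\begin{align}\label{estimates}
\begin{split}
|\langle y,y'\rangle|&\leq C|y||y'|,\qquad\qquad\qquad |[z,y]|\leq C|z||y|,\\
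|[y,y']_{\w}|&\leq C\Delta^{-1/2}|y||y'|,\qquad |[y,y']_{\m}|\leq C\Delta^{-1}|y||y'|.
\end{split}
\end{align}

We choose constants in the following order, all of them powers of $q$.
\begin{enumerate}[leftmargin=*]
\item $R_0$ satisfies $CR_0^2\leq|\varpi^{a'}|$, and $r_0$ is such that $\|y\|<r_0$ implies $|y|\leq|\varpi^a|R_0$.
\item $r>\max(r_0,C_1/r_0)$, where $C_1$ is the constant of Lemma~\ref{critical} below.
\item $R\geq R_0$ is such that $\|y\|<r$ implies $|y|\leq|\varpi^a|R$, and $\eta\leq R_0$ satisfies $CR\eta\leq|\varpi^{a'}|$.
\item $\epsilon$ is sufficiently small, and finally $\Delta$ is sufficiently large.
\end{enumerate}
Define lattices $\fN\subset\fK_0\subset\fK\subset\fL$ by
\begin{align*}
\fL&=\{Y\in\g:|Y_{\m}|\leq\epsilon,\ |Y_{\w}|\leq R\},&\fK&=\{Y\in\fL:|Y_{\w}|\leq R_0\},\\
\fK_0&=\{Y\in\fK:|\beta(Y)|\leq1\},&\fN&=\{Y\in\fK_0:|Y_{\w}|\leq\eta\},
\end{align*}
and write $\fL=\fL_{\m}\oplus\fL_{\w}$. Since $\beta$ vanishes on $\w$ and on $[\m,\g]$, \eqref{estimates} gives
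\begin{align}\label{brackets}
[\fL,\fL]\subset\varpi^{a'}(\fL_{\m}+\fN),\qquad[\fL,\fL_{\m}+\fN]\subset\varpi^{a'}\fN,\qquad[\fK,\fK]\subset\varpi^{a'}\fN.
\end{align}
These lattices lie in any prescribed neighborhood of $0$, once $\epsilon$ is small and $\Delta$ is large. They are thin, and $\theta=\psi\circ\beta\circ\log$ is a character of $\exp\fK$. The goal of this section is the following statement.

\begin{prop}\label{eigenvalue}
For every sufficiently small $\epsilon$ there are $\Delta$ and $c$ with the following property. Assume $\Delta_M(\beta)\geq\Delta$, and let $\pi$ be a smooth $k$-representation containing $\theta$. Then for some $i$ there is a nonzero linear form $e$ on $\cM^i(V_{\mu})$ such that
\begin{align*}
e\circ\pr\circ(w,1)=\lambda(\xi_{\beta}(w))\,e\circ\pr\qquad\text{on }\cM^i(V_{\lambda}\otimes V_{\lambda'}),
\end{align*}
for all $w\in W^c$, all $\lambda\in\Sigma$ and all $\widehat{G}$-maps $\pr:V_{\lambda}\otimes V_{\lambda'}\rightarrow V_{\mu}$.
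\end{prop}

Let $H\subset\pi$ be the span of a $\theta$-eigenvector under $\exp\fL$. It is a finite-dimensional direct summand of $\pi|_{\exp\fL}$. By \eqref{brackets}, $\exp\fN$ is normal and acts trivially on $H$, while $\exp\fL_{\m}$ is central modulo $\exp\fN$ and acts on $H$ by $\theta$.

If $g$ factors v-locally as in Lemma~\ref{factorization}, let $\cP(g)\subset\fL[\partial]/\fN[\partial]$ be the image of the sheaf of factors $h'$. It is a torsor under $\exp\fL/\exp\fN$. We have
\begin{align}\label{rules}
\cP(gg_1)=\cP(g),\qquad\cP(gs)=\cP(g)s,
\end{align}
whenever $g_1\in\fL[D]\cdot(\varpi^a\fN)[\partial]$ and $s\in\fL_{\m}[D']$. Indeed let $g=h'h$. The case $g_1\in\fL[D]$ is clear. For $g_1\in(\varpi^a\fN)[\partial]$, write $gg_1=h'(hg_1h^{-1})h$ and apply Lemma~\ref{factorization} for $\fN$ to the middle term. Finally $gs$ and $(h's)h$ differ by a commutator, which lies in $(\varpi^a\fN)[\partial]$ by \eqref{brackets}.

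Next we construct the tube. Let $\fu=\mathrm{Lie}\,U$ and put
\begin{align*}
\fu^+=\fu\otimes_E\cO(D),\qquad\fu^{\mu}=\Ad(t^{-\mu})\fu^+,\qquad\tB=\{u\in\fu^{\mu}:\|u\|<r\},\qquad\tB^+=\tB\cap\fu^+.
\end{align*}
By \eqref{estimates}, $\tB$ and $\tB^+$ are groups under both $*$ and $+$. Let $\bB$ and $\bA$ be the quotients $\tB/\tB^+$ for $*$ and for $+$ respectively. For $r'<r$, let $\bB_{r'}$ and $\bA_{r'}$ be the images of $\{\|u\|\leq r'\}$. The map $u\mapsto t^{\mu}\exp(u)$ embeds $\bB$ in the orbit $U(B_{\mathrm{dR}}^+)t^{\mu}$, which is a smooth open subspace of the Schubert variety $\Gr_{\leq\mu}\subset\Gr_{x_0}$. Denote its dimension by $d_{\mu}$. The group $\fu^{\mu}/\fu^+$ is an iterated extension of $d_{\mu}$ affine lines.

\begin{lem}\label{balls}
\begin{enumerate}[leftmargin=*]
\item\label{balls 1} $\bB$ is open in $\Gr_{\leq\mu}$ and $\bA$ is open in $\fu^{\mu}/\fu^+$. The subspaces $\bB_{r'}$ and $\bA_{r'}$ are proper, and have the same preimage in $\tB$.
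\item\label{balls 2} Pullback along $\tB\rightarrow\bB$ or $\tB\rightarrow\bA$, or along any base change of these maps, preserves the cohomology of bounded below complexes.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the elements $u(z)=\sum[z_{\alpha,j}]t^{-j}e_{\alpha}$, where $\alpha$ is a root of $U$, $1\leq j\leq\langle\alpha,\mu\rangle$, and $z$ varies over a perfectoid affine space. For either group law, this space surjects onto $\fu^{\mu}/\fu^+$: remove the polar terms one at a time, in order of increasing $\langle\alpha,\mu\rangle$ and then of decreasing $j$. Suppose that at a geometric point, $u(z)$ is equivalent to an element of norm at most $r'<r$. The same induction shows that every term of $u(z)$ has norm at most $r'$. Indeed a leading polar coefficient is bounded by Proposition~\ref{disc facts}~\eqref{maximum}, and by \eqref{estimates} each Campbell--Hausdorff correction is smaller than all of its arguments. So the preimage of $\bB$, or of $\bA$, is an open polydisc, while $\bB_{r'}$ and $\bA_{r'}$ are images of a proper polydisc. Since a v-surjection is a quotient map, the assertions on openness and properness follow. The bound on the corrections also shows that the two preimages in $\tB$ agree.

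Both maps in \eqref{balls 2} are v-locally projections with fiber $\tB^+$. This fiber is contracted by $(z,u)\mapsto[z]u$, where $z$ varies in the closed unit disc, and the disc is universally acyclic.
\end{proof}

Let $\cH$ be the local system on $\tB$ attached to $H$ and the torsor $\cP(\exp u)$. By \eqref{rules} it descends to $\bB$. It also descends to $\bA$. Indeed $[\fu,\fu]\subset\w\otimes E$, so by \eqref{brackets} the elements $\exp(u+u')$ and $\exp(u)\exp(u')$ agree modulo $(\varpi^a\fN)[\partial]$.

For $\phi\in\cO(\partial)$, the functions $\phi'\in\cO(D')$ with $\phi-\phi'\in\cO(D)$ form an $F$-torsor. Let $\cL(\phi)$ be the rank one local system obtained from it through $\psi$. It is multiplicative in $\phi$, and trivial if $\phi$ lies in $\cO(D)$ or in $\cO(D')$. By Proposition~\ref{disc facts}~\eqref{cousin} it is also trivial if $\|\phi\|\leq|\varpi^a|$.

Give $\fu^{\mu}/\fu^+$ the quotient norm. The $\fu$-components of the vectors $\Ad(\zeta)y_0$, $y_0\in\w$, define a finite-dimensional $F$-subspace $\Pi$ of $(\fu^{\mu}/\fu^+)(\bC)$.

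\begin{lem}\label{critical}
There is a constant $C_1$, independent of $\beta$ and $r$, with the following property. At a geometric point, let $v\in\fu^{\mu}$ and $y\in\w\otimes\cO(D')$ satisfy $v-y\in\w\otimes\cO(D)$. If the local system $\cL(\langle u,y\rangle)$ on $\bA$ is constant, then $v$ is within $C_1/r$ of $\Pi$.
\end{lem}
\begin{proof}
We first prove a scalar statement, by induction on $j$. If $\phi\in\cO(D)$ and $\cL(u\phi)$ is constant on the ball $\|u\|<\varrho$ in $t^{-j}\cO(D)/\cO(D)$, then $\phi$ is within $C(j)/\varrho$ of $t^j\cO(D)$.

On the affine line $t^{-1}\cO(D)/\cO(D)$, the torsor defining $\cL(u)$ is the space of sections of $\cO(x_0)$. This is a perfectoid open disc \cite[Proposition~II.2.2]{FS}, hence is connected. So $\cL(u)$ is nonconstant on the ball of some fixed radius $\kappa\geq1$. Write $\phi=[z]+t\phi_1$. Restricting to simple poles gives $|z|\varrho\leq\kappa$. Therefore $\cL(u[z])$ is trivial on the ball of radius $\varrho'=\varrho|\varpi^a|/\kappa$, and $\cL(tu\phi_1)$ is constant there. The map $u\mapsto tu$ makes this ball a torsor under a disc over the ball of radius $\varrho'$ in $t^{1-j}\cO(D)/\cO(D)$. Thus the induction hypothesis applies to $\phi_1$.

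Apply the scalar statement to each root $\alpha$ of $U$, with $\varrho=r|\alpha^{\vee}(\beta)|^{-1/2}$ and $\phi=\alpha^{\vee}(\beta)y_{-\alpha}$. It follows that $y$ is within $C/r$ of
\begin{align*}
\Ad(t^{-\mu})(\w\otimes\cO(D))=\Ad(\zeta)(\w\otimes\cO(D)).
\end{align*}
The operators $\Ad(\zeta)^{\pm1}$ multiply each root vector by a fixed function, so they are bounded. Hence $\Ad(\zeta)^{-1}y$, which is regular on $D'$, is within $C/r$ of a function regular on $D$. Decompose the difference by Proposition~\ref{disc facts}~\eqref{cousin}, enlarging the geometric point if needed. We find that $\Ad(\zeta)^{-1}y$ is within $C/r$ of a global section $y_0\in\w$. Now apply $\Ad(\zeta)$ and take $\fu$-components modulo $\fu^+$.
\end{proof}

\begin{lem}\label{gauss}
There is a nonzero class $\gamma\in H^j(\bB,\cH)$, for some $j$, whose restriction to $\bB\setminus\bB_{r'}$ vanishes for some $r'<r$.
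\end{lem}
\begin{proof}
By Lemma~\ref{balls} we can replace $\bB$ with $\bA$. It then suffices to show that the Poincar\'e pairing
\begin{align}\label{pairing}
R\Gamma_c(\bA,\cH)\otimes R\Gamma_c(\bA,\cH^{\vee})[2d_{\mu}]\rightarrow k
\end{align}
is nonzero, because it factors through $R\Gamma_c(\bA,\cH)\rightarrow R\Gamma(\bA,\cH)$ in the first variable.

Let $\mathbb{Y}\rightarrow\bA$ be the $\fL_{\w}$-torsor of those $y\in\fL_{\w}\otimes\cO^{\circ}(D')$ for which $y'=u-y$ is regular on $D$. By \eqref{brackets},
\begin{align*}
\exp(u)\equiv\exp(y)\exp(z)\exp(y')\mod(\varpi^a\fN)[\partial],\qquad z=-\tfrac12[y,y']_{\m}\in\varpi^a\fL_{\m}\otimes\cO^{\circ}(\partial).
\end{align*}
Each $z'\in\fL_{\m}\otimes\cO^{\circ}(D')$ with $z-z'$ regular on $D$ therefore gives a section $\exp(y)\exp(z')$ of $\cP(\exp u)$. As $\fL_{\m}$ acts on $H$ through $\psi\circ\beta$, the pullback of $\cH$ to $\mathbb{Y}$ is a sum of copies of
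\begin{align*}
\cL(\beta(z))=\cL(-\tfrac12\langle y,u\rangle).
\end{align*}
(Isomorphisms constructed over $\tB$ descend, by Lemma~\ref{balls}~\eqref{balls 2}.)

Let $(v,y_v)$ be a geometric point of $\mathbb{Y}$. We have $\langle u,v\rangle=0$, $\langle y,y_v\rangle\in\cO(D')$ and $\langle u-y,v-y_v\rangle\in\cO(D)$. Hence $\cL(-\tfrac12\langle y,v\rangle)\cong\cL(\tfrac12\langle u,y_v\rangle)$, and the local system $\cH(u+v)\otimes\cH^{\vee}(u)$ in the variable $u$ becomes a sum of copies of $\cL(\langle u,y_v\rangle)$ on $\mathbb{Y}$. Push forward along the pro-$p$ cover $\mathbb{Y}\rightarrow\bA$. We see that on $\bA$, this local system is a direct summand of a sum of local systems of the form
\begin{align*}
\cL(\langle u,y_v+y_0\rangle),\qquad y_0\in\w.
\end{align*}
These are multiplicative in $u$. A multiplicative rank one local system $\mathcal{F}$ with $H_c^j(\bA,\mathcal{F})\ne0$ is constant, since translation identifies $H_c^j(\bA,\mathcal{F})\otimes\mathcal{F}$ with a constant sheaf.

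Now let $\mathsf{p}(u,v)=v$ and define a complex on $\bA$ by
\begin{align*}
\cG=R\mathsf{p}_!\big(\cH(u+v)\otimes\cH^{\vee}(u)\big)[2d_{\mu}].
\end{align*}
It is overconvergent because $\bA$ is partially proper, so its support is detected at points of rank one. By the above and Lemma~\ref{critical}, the support is within $C_1/r<r_0$ of $\Pi$. The nonzero values of the norm on $\Pi$ form a discrete set. Consequently, on the open ball $O=\{\|v\|<r_0\}$, the support of $\cG$ is contained in $\bA_{r'}$ for some $r'<r_0$. Thus $R\Gamma(O,\cG)=R\Gamma_c(O,\cG)$.

By the choice of $r_0$ and Lemma~\ref{factorization} for $\fK_0$, the $\theta$-eigenvector defines a section $\sigma$ of $\cH$ over $O$. Choose $\sigma^{\vee}\in\cH_0^{\vee}$ with $\sigma^{\vee}(\sigma(0))=1$. The functor $R\mathsf{p}_![2d_{\mu}]$ is left adjoint to $\mathsf{p}^*$. Restricting the unit of this adjunction to $u=0$ gives a map $\cH\otimes\cH_0^{\vee}\rightarrow\cG$. So $\sigma\otimes\sigma^{\vee}$ defines a class in $H^0_c(O,\cG)$, and hence in $H^0_c(\bA,\cG)$. By the K\"unneth formula, $R\Gamma_c(\bA,\cG)$ is the source of \eqref{pairing}, and \eqref{pairing} is restriction to $v=0$ followed by the trace. It sends our class to $\sigma^{\vee}(\sigma(0))=1$.
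\end{proof}

\begin{proof}[Proof of Proposition~\ref{eigenvalue}]
The sheaf $\cH$ is a direct summand of $\cA|_{\bB}$, and $\cS_{V_{\mu}}|_{\bB}=k[d_{\mu}]$. Take $\gamma$ as in Lemma~\ref{gauss}, and choose a compactly supported class $\gamma^{\vee}$ on $\bB$, with coefficients in $\cH^{\vee}$, which pairs nontrivially with it. Set $i=j-d_{\mu}$. Define $e$ by restricting to $\bB$, projecting to $\cH$ and pairing with $\gamma^{\vee}$. The class $\gamma$ lifts to a class with support in $\bB_{r'}$, which is closed in $\Gr_{\leq\mu}$. By excision it comes from $\cM^i(V_{\mu})$, so $e\ne0$.

Fix $\lambda\in\Sigma$ and $\pr$. Since $\pr$ varies in a finite-dimensional space, it is enough to find $c$ for this pair. We will extend $e\circ\pr$ to a morphism of sheaves on a disc $\fD_m$ which is independent of $\beta$ and $\pi$.

Let $\Gamma\subset\Gr$ be the Schubert variety bounded by $\lambda$ at $x$ and by $\lambda'$ at $x_0$. It supports $\cS=\cS_{V_{\lambda}\boxtimes V_{\lambda'}}$. The sum of the roots of $U$ is a character of $M_E$, and defines a locally constant degree on $\Gr_M$. Let $\Gamma_M$ be the part of $\Gamma\cap\Gr_M$ of maximal degree, namely the degree of $\lambda+\lambda'$. Since $\lambda+\lambda'-\mu$ is a sum of positive coroots of $M$, the point $t^{\mu}$ over $x_0$ belongs to $\Gamma_M$. Maximality has two consequences. First, the image of $\Gamma_M$ in $\Gr_{M_{\ab}}$ is the section given by $\lambda$ at $x$ and $\lambda'$ at $x_0$. Second, the semi-infinite stratum of that degree for the parabolic subgroup opposite to $P$ meets $\Gamma$ only in $\Gamma_M$. Indeed a point of this stratum which is not fixed by $\mu(\mathbb{G}_m)$ has, as its other limit, a fixed point of strictly larger degree. Thus $\cS_M=\cS|_{\Gamma_M}$ is a component of a constant term of $\cS$, and is universally locally acyclic over the disc \cite[\S\S~IV.6, VI.3]{FS}.

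The locus of $y\in\Gamma_M$ where the $M$-bundle $\cE(t^{-\mu}y)$ is trivial is open. Its trivializations are meromorphic $M$-valued functions $s$ with $y=t^{\mu}s$. Impose the open condition that $s-1$ has norm less than $\epsilon'$ on $D'$, where $\epsilon'$ is small enough to ensure $s\in(\varpi^a\fL_{\m})[D']$. We obtain a torsor $\widetilde{\cU}\rightarrow\cU$, under an open subgroup of $\exp\fL_{\m}$, over an open neighborhood $\cU$ of $t^{\mu}$ in $\Gamma_M$. Let $f_{\cU}$ be the projection of $\cU$ to the disc.

The map $\pr$ gives a map from the stalk of $\cS_M$ at $t^{\mu}$ to $k[d_{\mu}]$. Dually, this is a class supported at $t^{\mu}$ with coefficients in the Verdier dual of $\cS_M|_{\cU_{x_0}}$. By universal local acyclicity the relative dual $\mathbb{D}\cS_M$ commutes with base change \cite[\S~IV.2]{FS}, so we get an element of the stalk of $R^{d_{\mu}}f_{\cU!}\mathbb{D}\cS_M$ at $x_0$. It extends to a class
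\begin{align*}
\delta\in H^{d_{\mu}}(\fD_m,Rf_{\cU!}\mathbb{D}\cS_M)
\end{align*}
for some $m$, because $x_0$ is the limit of these discs. Neither $\beta$ nor $\pi$ has entered the construction of $\cU$, $\delta$ and $m$. From now on we work over $\fD_m$.

Consider the map
\begin{align*}
\cU\times\tB\rightarrow\Gamma,\qquad(y,u)\mapsto t^{\mu}\exp(u)t^{-\mu}\cdot y.
\end{align*}
Since $t^{\mu}\exp(u)t^{-\mu}\in G(\cO(D))$, the pullback of $\cS$ is that of $\cS_M$. The pullback of $\cA$ is attached to the bundle $\cE(\exp(u)s)$. It has as a direct summand the local system attached to $H$ and
\begin{align*}
\cP(\exp(u)s)=\cP(\exp u)s,
\end{align*}
where we used \eqref{rules}. Changing the trivialization $s$ multiplies it by an element of $\exp\fL_{\m}$, which acts on $H$ by $\theta$. Hence this summand is $\Xi\boxtimes\cH$, where $\Xi$ is the local system on $\cU$ attached to $\widetilde{\cU}$ and $\theta$.

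Let $\chi$ be a character of $M_{\ab}(F)$ equal to $\psi\circ\beta\circ\log$ on a fixed neighborhood of the identity. The image of $s$ trivializes the $M_{\ab}$-bundle obtained by modifying the fixed bundle $\cE(t^{-\mu})$ by $\lambda$ at $x$ and $\lambda'$ at $x_0$. So $\Xi$ is pulled back from $\fD_m$, where it is the Hecke transform of $\chi$ for the torus $M_{\ab}$. By \ref{H1} and \ref{H3} it corresponds to the character $\lambda\circ\varphi_{\chi}$.

Now pull back to $\cU\times\tB$ and project to this summand. By Lemma~\ref{balls}~\eqref{balls 2}, we land in the cohomology of $\cU\times\bB$ with coefficients in $(\cS_M\otimes\Xi)\boxtimes\cH$. Pairing with $\delta\boxtimes\gamma^{\vee}$ and taking the trace along the fibers gives a morphism of sheaves on $\fD_m$,
\begin{align*}
R^if_*(\cA\otimes\cS)\rightarrow\Xi.
\end{align*}
Over $x_0$ the class $\delta$ is supported at $t^{\mu}$, where we may take $s=1$, and it is given there by $\pr$. Therefore the stalk of this morphism at $x_0$ is $e\circ\pr$. By \ref{H1} and Proposition~\ref{disc facts}~\eqref{monodromy}, $e\circ\pr$ transforms by $\lambda\circ\varphi_{\chi}$ under $W^{m-1}\cap W_E$. Since $\varphi_{\chi}=\xi_{\beta}$ on a fixed ramification subgroup, the proposition follows.
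\end{proof}

\section{The Langlands parameter}\label{parameter}
Proposition~\ref{eigenvalue} provides one eigenvalue in each $V_{\lambda}$. Because all of them are carried by the same linear form $e$, they determine a conjugacy class in $\widehat{G}$. The next lemma makes this precise.

Keep $T$, $M$ and $P$ as in \S~\ref{computation}, and let $\mu_0$ satisfy the conditions imposed there on $\mu$. Let $\Sigma$ be a finite set of dominant cocharacters which contains $\mu_0$ and generates $X_*(T)$. Fix finitely many invariant functions $\phi$ on $\widehat{G}$, defined over $\mathbb{Z}$, which separate semisimple classes in every characteristic.

\begin{lem}\label{covariant}
There are a positive multiple $\mu$ of $\mu_0$ with all $\lambda'$ dominant, an integer $j$, and $\widehat{G}$-maps $\pr_{\lambda}:V_{\lambda}\otimes V_{\lambda'}\rightarrow V_{\mu}$, such that the following holds over $\overline{\mathbb{F}}_{\ell}$ for all large $\ell$. For each $\phi$ and each $s\in\widehat{T}$, there are equivariant polynomial maps $\Phi_{\lambda}:\widehat{G}\rightarrow\mathrm{Hom}(V_{\mu},V_{\lambda}\otimes V_{\lambda'})$ with
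\begin{align}\label{identity}
(\phi(g)-\phi(s))^j\,\mathrm{id}_{V_{\mu}}=\sum_{\lambda\in\Sigma}\pr_{\lambda}\circ\big((g-\lambda(s))\otimes1\big)\circ\Phi_{\lambda}(g).
\end{align}
\end{lem}
\begin{proof}
We work over $\Q$ with $s$ as a variable, and then invert finitely many primes. Let $\widehat{P}^-$ be the parabolic subgroup with Levi part $\widehat{M}$ containing the negative roots, and $\mathcal{Y}=\widehat{G}/\widehat{P}^-$. Let $\mathcal{V}_{\lambda}$ be the homogeneous bundle on $\mathcal{Y}$ whose fiber is the irreducible $\widehat{M}$-module of highest weight $\lambda$. Then $H^0(\mathcal{Y},\mathcal{V}_{\lambda})=V_{\lambda}$, the line bundle $\mathcal{V}_{\mu_0}$ is very ample, and $\mathcal{V}_{\lambda'}=\mathcal{V}_{\lambda}^{\vee}\otimes\mathcal{V}_{\mu}$. Let $\pr_{\lambda}$ be contraction of sections.

On $\widehat{G}\times\widehat{T}\times\mathcal{Y}$, let $\mathcal{I}$ be the image of
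\begin{align*}
\bigoplus_{\lambda\in\Sigma}V_{\lambda}\otimes\mathcal{V}_{\lambda}^{\vee}\rightarrow\cO,\qquad v\otimes v'\mapsto v'((g-\lambda(s))v).
\end{align*}
Consider a zero of $\mathcal{I}$, which we may translate so that it lies over the base point of $\mathcal{Y}$. The equations for $\mu_0$ give $g\in\widehat{P}^-$. The other equations say that the Levi component of $g$ acts on the fiber of $\mathcal{V}_{\lambda}$ by the scalar $\lambda(s)$. Since $\Sigma$ generates $X^*(\widehat{T})$, the semisimple part of $g$ is conjugate to $s$. By the Nullstellensatz, $(\phi(g)-\phi(s))^j$ is a section of $\mathcal{I}$ for some $j$.

If $\mu$ is a large multiple of $\mu_0$, Serre vanishing shows that the surjection onto $\mathcal{I}$, twisted by $\mathcal{V}_{\mu}$, is surjective on global sections. Hence the left hand side of \eqref{identity} lifts through $\sum_{\lambda}\pr_{\lambda}\circ((g-\lambda(s))\otimes1)$. By complete reducibility the lift can be chosen equivariant.
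\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part~\eqref{main 1} is Proposition~\ref{existence}. For part~\eqref{main 2}, fix $T=T_i$ and let $X\in\Omega_{\Lambda}(\pi)\cap\ft^*$.

First assume that $\pi$ is supercuspidal. There are finitely many $M\supset T$ as in \S~\ref{computation}. For each of them choose $\mu$ and $\Sigma$ by Lemma~\ref{covariant}. By \ref{H3} we may compute $\varphi_{\pi}$ using a single prime $\ell$, large enough for \ref{H2} and for all these instances of the lemma. Given $B$, choose $\epsilon$ so small that $\psi(Y(\fL_{\m}))=1$ for all $Y\in\m^*$ with $|Y|\leq B$, and that $\fL_{\m}\subset\Lambda$. Then choose $\Delta(B)$ large enough for Proposition~\ref{eigenvalue}, for Lemma~\ref{elliptic}, and to ensure $\fL\subset\Lambda$.

Lemma~\ref{gap}~\eqref{gap 1} gives $M$ and $\beta$, with $B$ in a fixed finite set. By Lemma~\ref{elliptic}, $M$ satisfies the assumption of \S~\ref{computation}. Since $X-\beta\in\fK^{\perp}$, \ref{K1} shows that $\beta\in\Omega_{\fK}(\pi)$, that is, $\pi$ contains $\theta$.

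After an unramified twist, $\pi$ has an invariant $\overline{\mathbb{Z}}_{\ell}$-lattice \cite[II.4.12]{Vigneras}. As $\exp\fK$ is a pro-$p$ group, the reduction has an irreducible subquotient $\overline{\pi}$ which contains $\theta$. Let $e$ be the linear form given by Proposition~\ref{eigenvalue} for $\overline{\pi}$, let $w\in W^c$, and put $s=\xi_{\beta}(w)$. Apply \ref{H2} to \eqref{identity} and compose with $e$. The right hand side gives zero, so
\begin{align*}
(\phi(\varphi_{\overline{\pi}}(w))-\phi(\xi_{\beta}(w)))^j\,e=0.
\end{align*}
Excursion operators are defined integrally, hence $\phi(\varphi_{\overline{\pi}}(w))$ is the reduction of $\phi(\varphi_{\pi}(w))$. Both $\varphi_{\pi}(w)$ and $\xi_{\beta}(w)$ have $p$-power order, and reduction modulo $\ell$ is injective on conjugacy classes of such elements. So these two elements are conjugate. By \eqref{break}, $\xi_{\beta}=\xi_X$ on $W^c$ after a bounded increase of $c$. Only finitely many pairs $(M,B)$ occur, so one $c$ serves in all cases.

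We now pass from conjugacy of elements to conjugacy of homomorphisms. On $W^c$, the maps $\varphi_{\pi}$ and $\xi_X$ have the same kernel, so both factor through the finite abelian group $A=\xi_X(W^c)$. A finite abelian subgroup of $\widehat{G}$ normalizes a maximal torus \cite[II.5.16]{SS}. Hence, with $\nu=|\mathsf{W}_G|$, we may assume $\varphi_{\pi}(A^{\nu})\subset\widehat{T}$. Then $A^{\nu}$ is the union of the $\nu$ subgroups $\{\varphi_{\pi}=\omega\xi_X\}$, $\omega\in\mathsf{W}_G$. One of them has index at most $\nu$, so contains $A^{\nu\cdot\nu!}$. The $(\nu\cdot\nu!)$-th powers form an open subgroup of $\Art_E(W^c)$, which contains $\Art_E(W^{c'})$ for a fixed $c'$. Thus $\varphi_{\pi}=\omega\xi_X$ on $W^{c'}$, and the supercuspidal case is complete.

In general, let $(L,\sigma)$ be the supercuspidal support of $\pi$, where $L$ is one of finitely many standard Levi subgroups. Proposition~\ref{existence} for $L$ gives an element $X'$ attached to $\sigma$. By the supercuspidal case and \ref{H3}, $\varphi_{\pi}$ is conjugate to $\xi_{X'}$ on a fixed ramification subgroup. By Lemma~\ref{induced} and \eqref{break}, $\xi_{X'}$ is conjugate to $\xi_X$ on another such subgroup. The theorem follows.
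\end{proof}

\begin{proof}[Proof of Corollary~\ref{consequences}]
Two homomorphisms into $\widehat{T}$ are conjugate under $\widehat{G}$ if and only if they are conjugate under $\mathsf{W}_G$. Hence \eqref{cor 1} follows from the theorem and \eqref{break}.

The representation in \eqref{cor 2} restricts on a fixed $W^c$ to $\bigoplus_{\lambda}\xi_{\lambda(X_{\pi})+b}$. By \eqref{break}, its slopes are the numbers $\log^+|\lambda(X_{\pi})+b|+O(1)$. The Swan conductor is their sum.

For \eqref{cor 3}, put $X=X_{\pi}$. Given $B$, choose $c(B)\geq c$ such that $\xi_Y$ is trivial on $W^{c(B)}$ when $|Y|\leq B$. Apply Lemma~\ref{gap}~\eqref{gap 1} with $\Delta(B)$ so large that the stabilizer of $\xi_{\beta}|_{W^{c(B)}}$ in $\mathsf{W}_G$ is $\mathsf{W}_M$. This is possible by \eqref{break} and Lemma~\ref{gap}~\eqref{gap 2}. The centralizer of $\xi_{\beta}(W^{c(B)})$ in $\widehat{G}$ is then $\widehat{M}$. Let $\chi$ be a character of $M_{\ab}(F)$ equal to $\psi\circ\beta\circ\log$ on a fixed neighborhood of the identity. Taking $c(B)$ large enough and conjugating, we have $\varphi_{\pi}=\xi_{\beta}=\varphi_{\chi}$ on $W^{c(B)}$.

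For $w\in W$, choose $n_w\in{}^LG$ over $w$ which normalizes $\widehat{T}$ and acts on it by the Galois action coming from $T$. Then $n_w$ and $\varphi_{\pi}(w)$ act in the same way on $\xi_{\beta}(W^{c(B)})$, so $n_w^{-1}\varphi_{\pi}(w)\in\widehat{M}$. Hence $\varphi_{\pi}(w)$ acts on the connected center of $\widehat{M}$, which is the dual of $M_{\ab}$, by the Galois action. It follows that $\varphi_0=\varphi_{\chi}^{-1}\varphi_{\pi}$ is a parameter. It is trivial on $W^{c(B)}$, and $B$ belongs to a fixed finite set.
\end{proof}

\section{The discs on the Fargues--Fontaine curve}\label{disc}
It remains to prove Proposition~\ref{disc facts}. The argument for part~\eqref{monodromy} transfers to the curve the description of ramification groups by connected components of discs, as in Abbes and Saito \cite{AS}.

\begin{proof}[Proof of Proposition~\ref{disc facts}]
For \eqref{maximum} we can assume that $S$ is a geometric point, with field $\bC'$. Then $\cO(D)=A[1/\varpi]$, where $A$ is the $\varpi$-adic completion of $W_{\fo}(\cO_{\bC'})[t]$. In $A$ the element $[\varpi^{\flat}]=\varpi(1-\varpi^{m_0-1}t)$ is a unit multiple of $\varpi$, and
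\begin{align*}
A/\varpi=(\cO_{\bC'}/\varpi^{\flat})[t].
\end{align*}
Scale a nonzero $\phi\in\cO(D)$ into $A\setminus\varpi A$, and divide by the Teichm\"uller lift of the largest coefficient of its reduction. This shows that $\phi=[z]\phi_0$, where $\phi_0\in A$ has nonzero image in the polynomial ring over the residue field of $\bC'$. It follows that $\phi\mapsto|z|$ is a multiplicative norm. It defines a point of $\partial$ at which every $|\phi|$ attains its maximum on $D$. This proves \eqref{maximum}. It also shows that $\cO(D)$ is a domain, so $D$ is connected.

For \eqref{monodromy}, let $L/\breve{F}$ be a finite Galois extension containing $E$. It suffices to show that $\mathrm{Gal}(L/\breve{F})^{m-1}$ preserves the connected component of $\fD_m\times_{\breve{F}}L$ through the natural lift of $x_0$. Indeed, a vector in the first stalk and its image extend to sections over this cover for large $L$, and the morphism matches these sections on the whole component.

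Let $\varpi_L$ be a uniformizer of $L$ with Eisenstein polynomial $h$, and put $\tau=[\varpi_L^{\flat}]$. The element $h(\tau)$ is primitive of degree one and vanishes at $x_0$, so it is a unit multiple of $\varpi-[\varpi^{\flat}]$. The cover is therefore the subset of $Y_{\bC}\times_{\breve{F}}L$ defined by
\begin{align*}
\prod_{\sigma\in\mathrm{Gal}(L/\breve{F})}|\tau-\sigma\varpi_L|\leq|\varpi|^m.
\end{align*}
Let $\varphi_{L/\breve{F}}$ be the Herbrand function, and let $j$ be the least integer with $\varphi_{L/\breve{F}}(j-1)\geq m-1$. Note that $j\geq2$. By \cite[Chapter~IV, \S~3, Lemma~3]{Serre},
\begin{align*}
\prod_{\sigma}\max(|\varpi_L|^j,|\sigma\varpi_L-\varpi_L|)=|\varpi|^{\varphi_{L/\breve{F}}(j-1)+1}\leq|\varpi|^m.
\end{align*}
So the cover contains the disc $\{|\tau-\varpi_L|\leq|\varpi_L|^j\}$. This disc is connected, by the first paragraph applied to $L$, and it contains the lift of $x_0$. It is stable under the lower ramification group of index $j-1$, which is $\mathrm{Gal}(L/\breve{F})^{m-1}$.

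For \eqref{cousin}, recall that $H^1(\cX_S,\cO)$ vanishes pro-\'etale locally on $S$ \cite[Proposition~II.2.5]{FS}. By the Mayer--Vietoris sequence, every section of $\cO(\partial)$ lies in $\cO(D')+\cO(D)$ after passing to an affinoid cover. Suppose there is no uniform bound. Then for each $j$ there are $S_j=\Spa(R_j,R_j^+)$ and $\phi_j\in\cO^{\circ}(\partial_{S_j})$ such that on no cover does $\phi_j$ have a decomposition with both norms at most $q^{2j}$. Let $S$ be the affinoid perfectoid space with $R^+=\prod_jR_j^+$ and $R=R^+[1/\varpi^{\flat}]$. The $S_j$ are disjoint open and closed subsets of $S$, and $\phi=\sum_j\varpi^j\phi_j$ converges in $\cO(\partial_S)$. Decompose $\phi$ on an affinoid cover, with both norms at most $C$. Restricting to $S_j$ gives a decomposition of $\phi_j$ with norms at most $Cq^j$. For large $j$ this is a contradiction.
\end{proof}

\end{document}
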